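\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\Lambda}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
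\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Tamagawa factors and anticyclotomic Euler systems in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross and Zagier predicted that the square of the index of a Heegner point accounts for the Tamagawa numbers as well as for the Tate--Shafarevich group. We prove the corresponding upper bound for conjugate self-dual $p$-adic Galois representations of any rank over a CM field. If the initial class of a split anticyclotomic Euler system is non-zero, then the Selmer group has rank one, and the square of the index of this class is divisible by the order of the Tate--Shafarevich group times the product of the Tamagawa factors at all split places prime to $p$. There is no error term and no ordinarity assumption. The residual representation is only required to be absolutely irreducible and to admit a suitable element without fixed vectors. We apply this to the Euler system of Gan--Gross--Prasad diagonal cycles constructed by Lai and Skinner.
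\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a CM field $K$ with maximal totally real subfield $F$. Our coefficient ring $\OO$ is the valuation ring of a $p$-adic field, with uniformizer $\pi$. Let $T$ be an $\OO$-lattice in a geometric representation $V$ of $G_K$ whose complex conjugate is isomorphic to $V^*(1)$. Special cycles on Shimura varieties supply many such $T$ with Selmer classes over the ring class fields of $K$, linked by norm relations at the primes which split in $K/F$. These collections are the \emph{split anticyclotomic Euler systems} of Jetchev, Nekov\'a\v{r} and Skinner (see \cite[\S8]{ACR}). Examples of arbitrarily large rank are given in \cite{LS} and \cite{Dis}.

The first example is that of Heegner points. Kolyvagin \cite{Kol} bounded the Tate--Shafarevich group by the square of the index of the Heegner point, whereas the conjecture of Gross and Zagier \cite[V.2]{GZ} says that this square also contains the product of the Tamagawa numbers. Jetchev \cite{Jet} recovered one of these factors for Heegner points, and B\"uy\"ukboduk \cite{Buy} recovered one for Euler systems of cyclotomic type. Both use the fact that at a bad prime the classes are unramified, which is stronger than being finite in the sense of Bloch and Kato. For elliptic curves over $\QQ$ the whole product has since been obtained from Iwasawa main conjectures \cite{BCGS,CS}, and \cite{OAI} announces the full Birch and Swinnerton-Dyer formula in rank at most one. For Euler systems of cyclotomic type the whole product appears in the work of Sakamoto and Kurihara \cite{SK}.

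Less is known about anticyclotomic systems in higher rank. Under large image hypotheses, a non-zero initial class forces the Selmer group to have rank one \cite{LTXZZ,LS}. At ordinary primes there is also a divisibility in an Iwasawa main conjecture \cite{LTX}. As far as we know, the bound of Gross--Zagier shape, with the Tamagawa product and with no restriction on the reduction at $p$, has not been established. We prove it here.

Write $\Sha(T)$ for the Bloch--Kato Tate--Shafarevich group, $t_w(T)$ for the $\pi$-adic valuation of the Tamagawa factor at $w\nmid p$, and $\ind(z)$ for the exponent of the largest power of $\pi$ dividing a class $z$.

\begin{thma}
Assume that $T/\pi T$ is absolutely irreducible and that some element of $G_{K(\mu_p)}$ has no non-zero fixed vector in $T/\pi T$. If the initial class $z_K$ of a split anticyclotomic Euler system for $T$ is non-zero, then $\dim H^1_f(K,V)=1$ and
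\[
\length\Sha(T)+\sum_{w\nmid p,\ w\text{ split over }F}t_w(T)\ \le\ 2\ind(z_K).
\]
\end{thma}

This is Theorem~\ref{main} below. At $p$ the representation need only be de Rham, and no norm relation at $p$ is used. We also do not ask for an element $\tau$ with $V/(\tau-1)V$ of dimension one.

Now let $T_\Pi$ be the lattice of rank $n(n+1)$ that Lai and Skinner attach to a Rankin--Selberg product $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ of minimal weight and root number $-1$, and let $z_\Pi$ be the class of the diagonal cycle. Their construction assumes the expected description of the cohomology of unitary Shimura varieties \cite[Hypothesis 2.11]{LS}, and the next two statements inherit this assumption.

\begin{thmb}
If $T_\Pi$ satisfies the two residual conditions of Theorem A and $z_\Pi\ne0$, then
\[
\length\Sha(T_\Pi)+\sum_{w\nmid p,\ w\text{ split over }F}t_w(T_\Pi)\le2\ind(z_\Pi).
\]
\end{thmb}

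For symmetric powers of elliptic curves, the classical Tamagawa numbers appear.

\begin{thmc}
Suppose $\Pi$ comes from $\Sym^aE_1\otimes\Sym^bE_2$, where $E_1,E_2$ are modular non-CM elliptic curves over $F$, $\{a,b\}=\{n-1,n\}$ and $a$ is odd. Assume that $p>n$ and that the image of $G_K$ on $E_1[p]\times E_2[p]$ contains $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_p)$. Then
\[
z_\Pi\in\Big(\prod_v c_v(E_1)\Big)H^1_f(K,T_\Pi).
\]
Here $v\nmid p$ runs over the primes of $F$ which split in $K$ and at which $E_1$ has split multiplicative reduction and $E_2$ has good reduction.
\end{thmc}

See Corollaries~\ref{ggp} and~\ref{sym}. Corollary~\ref{cm} is an unconditional application to Shimura curves over totally real fields.

The proof does not use Kolyvagin derivatives. As in \cite{Buy,Jet}, we impose the unramified condition at bad places, but we do so in a Selmer complex \cite{Nek}. Twisting by tame anticyclotomic characters and passing to a limit turns this complex into a square matrix $A$ over $\OO[[X_1,X_2]]$. The Euler system gives a column $\mathbf z$ with $A\mathbf z=0$, and its complex conjugate gives a row $\mathbf y$ with $\mathbf yA=0$. We show that $\mathbf{zy}$ is an integral multiple of the adjugate of $A$. To do so we add variables in which $A$ becomes, to first order, a generic alternating matrix. Theorem A follows on setting $X_1=X_2=0$.

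The limit is a form of Taylor--Wiles patching; ultrafilters were used to patch Selmer groups by Sweeting \cite{Swe}. The first-order terms are height pairings of Mazur--Tate type, viewed as Bockstein maps as in \cite[Chapter 11]{Nek}. First-order Bockstein maps and auxiliary primes with invertible Euler factor are also used in \cite{HR}, for Euler systems of cyclotomic type.

\section{Technical Results}

\subsection{Basic Definitions}

\subsubsection{Notation}
Let $T$ be a free $\OO$-module of finite rank with a continuous action of $G_K$, ramified at finitely many places. Put $V=T[1/p]$, $W=V/T$ and $\Tb=T/\pi T$. For a finite place $v$ of $K$ we write $G_v$, $I_v$ and $\Fr_v$ for a decomposition group, its inertia subgroup and an arithmetic Frobenius, and $\bar v$ for the conjugate place. Cochains on Galois groups are continuous. We fix a generator of $\ZZ_p(1)$, which identifies the group $\mu_{p^m}$ with $\ZZ/p^m$.

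Fix a complex conjugation $c\in G_F$ and put $g^c=cgc$. If $M$ is a $G_K$-module, $M^c$ denotes the same module with $g$ acting as $g^c$. For a $1$-cocycle $x$ with values in $M$, the formula $x^c(g)=x(g^c)$ defines a $1$-cocycle with values in $M^c$. This gives a linear isomorphism $H^1(K,M)\cong H^1(K,M^c)$ which exchanges the places $v$ and $\bar v$.

\subsubsection{Local conditions and Selmer groups}
Let $H^1_f(K_v,V)$ be the subspace defined in \cite{BK}; for $v\nmid p$ it consists of the unramified classes. Let $H^1_f(K_v,T)$ be its inverse image and $H^1_f(K_v,W)$ its image. These conditions define the Selmer groups $H^1_f(K,-)$, and likewise over finite extensions of $K$. We let $\Sha(T)$ be the quotient of $H^1_f(K,W)$ by its maximal divisible submodule.

For $w\nmid p$ put $\Phi_w=H^1(I_w,T)_{\rm tors}$ and $H^1_{\rm ur}(K_w,T)=H^1(G_w/I_w,T^{I_w})$. Inflation--restriction gives
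\[
H^1_f(K_w,T)/H^1_{\rm ur}(K_w,T)\cong\Phi_w^{\Fr_w=1},
\]
and we define $t_w(T)$ to be the length of this module. It is zero if $T$ is unramified at $w$. For the Tate module of an elliptic curve it is $\ord_p(c_w)$.

\subsubsection{Euler systems}
For an ideal $\nn$ of $\OO_F$, let $K[\nn]$ be the ring class field of conductor $\nn$. We normalize it so that its norm group is generated by $K^\times$, $K_\infty^\times$, the id\`eles of $F$ and the local units of $\OO_F+\nn\OO_K$. Then $c$ acts on $\Gal(K[\nn]/K)$ by inversion.

Call a prime $\ell\nmid p$ of $F$ \emph{admissible} if it splits in $K$, its norm is $1$ modulo $p$, and at both places $\lambda\mid\ell$ the module $T$ is unramified and $\Fr_\lambda-1$ is invertible on $\Tb$.

\begin{define}\label{es}
Let $\PP$ consist of all but finitely many admissible primes. An \emph{Euler system} for $T$ is a collection of classes $z_\nn\in H^1_f(K[\nn],T)$, indexed by the square-free products $\nn$ of primes in $\PP$, such that
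\[
\mathrm{cor}_{K[\nn\ell]/K[\nn]}\,z_{\nn\ell}=P_{\nn,\ell}\cdot z_\nn
\]
for elements $P_{\nn,\ell}\in\OO[\Gal(K[\nn]/K)]$ whose augmentations lie in $\OO^\times$. Its \emph{initial class} is $z_K=\mathrm{cor}_{K[1]/K}\,z_1$.
\end{define}

A split anticyclotomic Euler system of Selmer classes in the usual sense gives such a collection, after corestriction if larger ring class fields are used. Indeed, at an admissible prime each of the usual Euler polynomials takes a unit value at $1$.

\subsection{Hypotheses}\label{hypo}
The following are in force for the rest of this section.
\begin{description}
\item[H1] $\Tb$ is absolutely irreducible.
\item[H2] There is $\sigma\in G_{K(\mu_p)}$ such that $\sigma-1$ is invertible on $\Tb$.
\item[H3] $V$ is de Rham at the places above $p$, and $V^c\cong V^*(1)$.
\end{description}

\begin{rem}\label{remhyp}
(1) By \textbf{H1}, the stable lattices in $V$ are homothetic. Hence \textbf{H3} gives a perfect pairing $(\ ,\ ):T\times T\to\OO(1)$ with $(gu,g^cu')=g(u,u')$. By Schur's lemma $(u',u)=\varepsilon(u,u')$ for a sign $\varepsilon$. The finite conditions for $V$ and $V^c$ are exact orthogonal complements \cite[Proposition 3.8]{BK}.

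(2) If $g\in G_{K(\mu_p)}$ and $g-1$ is invertible on $\Tb$, the pairing shows that $g^c-1$ is invertible too. In particular $H^0(K,\Tb)=H^0(K,\Tb^c)=0$, and $H^1(K,T)$ is torsion-free.

(3) We replace $\sigma$ by its prime-to-$p$ part in the procyclic group it generates. This does not change its eigenvalues on $\Tb$. Now $\sigma$ acts trivially on every Galois pro-$p$ extension of $K(\mu_p)$.
\end{rem}

Let $\Sigma$ be the set of places $w\nmid p$ of $K$ which are split over $F$ and at which $T$ ramifies. Choose a finite $c$-stable set $S_0$ of finite places, disjoint from $\Sigma$, which contains the places above $p$ and the remaining ramified places, and which generates the class group of $K$. Put $S=S_0\cup\Sigma$, and remove from $\PP$ the primes below $S$.

\subsection{Auxiliary characters}
For a finite $c$-stable set of finite places $S'\supset S_0$ and for $m\ge1$, put
\[
K(S',m)=K\big(\mu_{p^m},(\OO_{K,S'}^\times)^{1/p^m}\big).
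\]
For $\alpha\in K^\times$, let $k_\alpha:G_{K(\mu_{p^m})}\to\ZZ/p^m$ be its Kummer character.

\begin{lemma}\label{chars}
Suppose that $g\in G_K$ fixes $K(S',m)$ and that $g-1$ is invertible on $\Tb$. Let $L/F$ be a finite Galois extension containing $K$. There are infinitely many $\ell=\lambda\bar\lambda\in\PP$ such that $\Fr_\lambda=g$ on $L$, for a suitable choice of $G_\lambda$, and for which there is a character $\chi_\lambda:\Gal(K[\ell]/K)\to\ZZ/p^m$ with the following properties.
\begin{itemize}
\item[(i)] $\chi_\lambda$ is trivial on $G_v$ for $v\in S'$.
\item[(ii)] On each of $I_\lambda$ and $I_{\bar\lambda}=I_\lambda^c$, it is the tame character with values in $\mu_{p^m}$.
\item[(iii)] If $w\notin S'$ is prime to $\ell$ and $w\OO_{K,S'}=(\alpha)$, then $\chi_\lambda(\Fr_w)=\pm k_{\alpha/\bar\alpha}(\Fr_\lambda)$, with a universal sign.
\end{itemize}
\end{lemma}

\begin{proof}
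Enlarge $L$ so that it contains $K(S',m)$ and $K(\Tb)$. Chebotarev's theorem gives infinitely many $\lambda$ of degree one with the required Frobenius, and almost all of them lie above primes of $\PP$.

The $p^m$-th power residue symbol at $\lambda$ is trivial on $\OO_{K,S'}^\times$, and $\OO_{K,S'}$ is a principal ideal domain. So the symbol extends uniquely to an id\`ele class character $\psi$ which is trivial at $S'$ and unramified outside $\lambda$. After a change of sign, the corresponding Galois character is the tame character on $I_\lambda$. Evaluating on the principal id\`ele $\alpha$ gives $\psi(\Fr_w)=\pm k_\alpha(\Fr_\lambda)$.

Put $\chi_\lambda(h)=\psi(h)-\psi(h^c)$. This character is trivial on the id\`eles of $F$ and has conductor $\ell$, so it factors through $\Gal(K[\ell]/K)$. It satisfies (i) and (iii). It satisfies (ii) at $\bar\lambda$ as well as at $\lambda$, because $c$ acts on $\mu_{p^m}$ by $-1$.
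\end{proof}

\begin{lemma}\label{nonsplit}
There are non-zero elements $e_w\in\ZZ_p$, for $w\in\Sigma$, with the following property. For every $m$ there are infinitely many characters $\chi_\lambda$ as in Lemma~\ref{chars}, with $S'=S_0$, such that $\chi_\lambda(\Fr_w)\equiv e_w \pmod{p^m}$ for all $w\in\Sigma$.
\end{lemma}

\begin{proof}
Write $w\OO_{K,S_0}=(\alpha_w)$. The $\alpha_w$ are multiplicatively independent modulo $\OO_{K,S_0}^\times$, and $w\neq\bar w$. By Kummer theory, the map $G_{K(\mu_{p^\infty})}\to\Hom(\OO_{K,S}^\times,\ZZ_p)$ has open image. So some $\gamma\in G_{K(\mu_{p^\infty})}$ maps to a homomorphism which kills $\OO_{K,S_0}^\times$ and is non-zero on every $\alpha_w/\bar\alpha_w$. Replace $\gamma$ by a power acting trivially on $\Tb$. Now apply Lemma~\ref{chars} with $g=\gamma\sigma$ and $L\supset K(S,m)$.
\end{proof}

\subsection{Selmer complexes and duality}\label{complexes}
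By a \emph{twist} we mean a pair $(\nn,\chi)$, where $\nn$ is a square-free product of primes in $\PP$ and $\chi$ is a homomorphism from $\Gal(K[\nn]/K)$ to a finite abelian $p$-group $\Delta$ which is trivial on $G_v$ for all $v\in S_0$. Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $\nn$, and put $R=\OO[\Delta]$.

For a quotient ring $B$ of $R$, let $M=T_B$ be $T\otimes_\OO B$, with $G$ acting on $B$ through $\chi$. As $\chi(g^c)=\chi(g)^{-1}$, the pairing of Remark~\ref{remhyp} extends to a perfect $B$-bilinear $G$-equivariant pairing $M\times M^c\to B(1)$.

If $v$ lies above an admissible prime, then $H^i(G_v,\Tb)=0$ for all $i$, by local duality and the Euler characteristic formula. By d\'evissage the same holds for $M$ and $M^c$.

For $v\in S$ define a subcomplex $U_v\subset C^\bullet(G_v,M)$, in degrees $0$ and $1$, by
\[
U_v=\begin{cases}[\,T\to Z^1_f(G_v,T)\,]\otimes_\OO B& v\in S_0,\\[2pt]
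[\,T^{I_v}\otimes B\to Z^1(G_v/I_v,T^{I_v}\otimes B)\,]& v\in\Sigma.\end{cases}
\]
Here $Z^1_f$ is the saturated submodule of cocycles whose classes are finite. Put
\[
C(M)=\mathrm{Cone}\Big(C^\bullet(G,M)\lra\bigoplus_{v\in S}C^\bullet(G_v,M)/U_v\Big)[-1],
\]
with differential $d(x,(b_v))=(dx,(x_v-db_v))$.

Adding a prime of $\PP$ to $\nn$, without changing $\chi$, changes $C(M)$ by a quasi-isomorphism. Indeed, the cone of inflation is built from the complexes $R\Gamma(G_v/I_v,M(-1))$ at the new places, and these are acyclic. In particular $C(T)$ is independent of the twist.

Let $\Sel^*(M^c)\subset H^1(G,M^c)$ consist of the classes orthogonal to $U^1_v$ for all $v\in S$. Let $(\omega,(b_v))$ be a $2$-cocycle of $C(M)$ and let $y$ represent a class in $\Sel^*(M^c)$. For $v\mid\nn$ choose $b_v$ with $db_v=\omega_v$. Since $H^3(G,B(1))=0$, we may choose a cochain $e$ with $de=\omega\cup y$. Define
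\begin{equation}\label{pairing}
\big\langle(\omega,(b_v)),y\big\rangle=\sum_{v\in S\text{ or }v\mid\nn}\inv_v(b_v\cup y_v-e_v)\in B.
\end{equation}
By global reciprocity this is a well-defined pairing $H^2(C(M))\times\Sel^*(M^c)\to B$. It is compatible with quotients of $B$ and with enlarging $\nn$.

\begin{prop}\label{duality}
\begin{itemize}
\item[(i)] If $B$ is a finite Gorenstein ring, the pairing \eqref{pairing} is perfect.
\item[(ii)] If $x\in H^1(G,M)$ comes from $H^1(C(M))$, then $x^c\in\Sel^*(M^c)$.
\item[(iii)] There are positive integers $b,h$, depending only on $T$, such that the kernel of $H^1(C(M))\to H^1(G,M)$ is killed both by $\pi^b$ and by $\prod_{w\in\Sigma}(\chi(\Fr_w)^h-1)$. This kernel is zero if $B$ is flat over $\OO$.
\end{itemize}
\end{prop}

\begin{proof}
(i) For such $B$, duality over $B$ agrees with Pontryagin duality. Write $\Sha^i$ for the groups of locally trivial classes in $H^i(G,-)$. There is an exact sequence
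\[
H^1(G,M)\to\bigoplus_{v\in S}H^1(G_v,M)/\mathrm{im}\,H^1(U_v)\to H^2(C(M))\to\Sha^2(M)\to0.
\]
On the cokernel of the first map, \eqref{pairing} is the sum of the local pairings. On $\Sha^2(M)\times\Sha^1(M^c)$ it is the Poitou--Tate pairing. By \cite[Theorem I.4.10]{Mil}, the cokernel is dual to $\Sel^*(M^c)/\Sha^1(M^c)$, and $\Sha^2(M)$ is dual to $\Sha^1(M^c)$.

(ii) At $S_0$ finite classes are orthogonal to finite classes. At $\Sigma$ unramified classes are orthogonal to unramified classes.

(iii) The kernel is a quotient of $\bigoplus_v H^0(C^\bullet(G_v,M)/U_v)$. The terms at $S_0$ vanish. The term at $w\in\Sigma$ is contained in the Frobenius invariants of $N_w=M^{I_w}/(T^{I_w}\otimes B)$, and $N_w=0$ if $B$ is flat.

For suitable $g_1,\dots,g_j\in I_w$, the map $(g_i-1)_i:T/T^{I_w}\to T^j$ is injective. It therefore has a left inverse up to a factor $\pi^b$, and so $\pi^b$ kills $N_w$. Choose $h$ such that $\Fr_w^h$ is trivial on $T/\pi^bT$. Then $\Fr_w^h$ acts on $N_w\subset(T/T^{I_w})\otimes B$ as the scalar $\chi(\Fr_w)^h$, which proves the claim.
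\end{proof}

\subsection{Comparison of the unramified and the finite conditions}
Let $C_f(T)$ be defined like $C(T)$, but with $[T\to Z^1_f(G_v,T)]$ at every $v\in S$. Then $H^1(C_f(T))=H^1_f(K,T)$. The proof of Proposition~\ref{duality}(i), applied modulo all powers of $\pi$, shows that $H^2(C_f(T))$ is the Pontryagin dual of $H^1_f(K,W^c)\cong H^1_f(K,W)$, and that
\begin{equation}\label{fdual}
\Hom_\OO(H^2(C_f(T)),\OO)=H^1_f(K,T^c),\qquad \length H^2(C_f(T))_{\rm tors}=\length\Sha(T).
\end{equation}
The natural map $C(T)\to C_f(T)$ gives an exact sequence
\begin{equation}\label{compare}
0\to H^1(C(T))\to H^1_f(K,T)\to\bigoplus_{w\in\Sigma}\Phi_w^{\Fr_w=1}\to H^2(C(T))\to H^2(C_f(T))\to0.
\end{equation}
In particular $H^1(C(T))$ and $H^2(C(T))$ both have rank $\dim H^1_f(K,V)$.

\begin{lemma}\label{model}
Let $d=\dim H^1(C(\Tb))$. For every twist, $C(T_R)$ is represented by a complex $R^d\to R^d$ in degrees $1$ and $2$, whose base change to any quotient $B$ represents $C(T_B)$. Any such model of $C(T_B)$ lifts to a model of $C(T_R)$.
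\end{lemma}

\begin{proof}
The global and local cochain complexes of $T_R$ are perfect and commute with derived base change \cite[Proposition 1.6.5]{FK}. The same is clear for the $U_v$, hence it holds for $C(T_R)$.

We have $H^0(C(\Tb))\subset H^0(K,\Tb)=0$. The group $H^3(C(\Tb))$ is the cokernel of $H^2(G,\Tb)\to\bigoplus_vH^2(G_v,\Tb)$, which is dual to $H^0(K,\Tb^c)=0$. There is no cohomology in higher degrees. So the minimal free model of $C(T_R)$ over the local ring $R$ lies in degrees $1$ and $2$. Its two ranks agree, because the Euler characteristic of $C(T)$ is zero. The last assertion follows from the uniqueness of minimal models, by lifting bases.
\end{proof}

Now fix an Euler system for $T$. By Shapiro's lemma, $z_\nn$ gives a class $z_{\nn,\chi}\in H^1(G,T_R)$ for every twist. An element of $R$ with unit augmentation is a unit. The norm relations therefore imply:
\begin{equation}\label{norm}
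\text{if $\nn\mid\nn'$ and $\chi$ is a quotient of $\chi'$, then $z_{\nn',\chi'}$ maps into $R^\times z_{\nn,\chi}$.}
\end{equation}

\begin{lemma}\label{unram}
The class $z_{\nn,\chi}$ lies in the submodule $H^1(C(T_R))$ of $H^1(G,T_R)$.
\end{lemma}

\begin{proof}
At $v\in S_0$ the character $\chi$ is trivial, so the class lies in $H^1_f(K_v,T)\otimes R$, as required. Let $w\in\Sigma$. Since the class is finite at $w$, its restriction to $I_w$ is a Frobenius-invariant element of $\Phi_w\otimes R$. We must show that this element is zero.

Choose $j\geq1$ such that $\Fr_w^j$ is trivial on $\Phi_w$ and $\chi(\Fr_w)^j=1$. Take $\chi_\lambda$ as in Lemma~\ref{nonsplit}, with $\ell\nmid\nn$, and consider the twist $(\nn\ell,\chi\times\chi_\lambda)$. The restriction of its class to $I_w$ lies in $(\Phi_w\otimes R)[\ZZ/p^m]$ and is invariant under translation by $je_w\in\ZZ/p^m$. Its augmentation in $\Phi_w\otimes R$ is thus divisible by the order of $je_w$ in $\ZZ/p^m$. As $e_w\ne0$, this augmentation vanishes for large $m$. Now apply \eqref{norm}.
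\end{proof}

\subsection{First-order deformations}\label{firstorder}
Let $(\nn,\chi)$ be a twist, $B$ a finite quotient of $R$, and $M=T_B$. Let $S'$ consist of $S$ and the places dividing $\nn$. Take $\xi,\xi'\in H^1(C(M))$, and let $x,x'$ be their underlying cocycles on $G$.

The class of $x\cup x'^c$ is locally trivial by Proposition~\ref{duality}(ii). Since $S'$ generates the class group, $H^2(G,B(1))$ injects into the sum of the local groups. Hence there is a cochain $\varphi:G\to B(1)$ with $d\varphi=x\cup x'^c$. For $g\in G$ such that $g-1$ is invertible on $\Tb$, and therefore on $M$, put
\begin{equation}\label{deff}
f(g)=\varphi(g)-\big((g-1)^{-1}x(g),\,x'(g^c)\big)\in B.
\end{equation}

\begin{lemma}\label{bockstein}
Let $\chi_\lambda$ be a character given by Lemma~\ref{chars} for the set $S'$, with $p^mB=0$. Let $\beta:H^1(C(M))\to H^2(C(M))$ be the connecting map for the twist of $M\otimes_BB[Y]/(Y^2)$ by $1+Y\chi_\lambda$. Then
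\[
\langle\beta(\xi),x'^c\rangle=\pm\big(f(\Fr_\lambda)+f(\Fr_\lambda^c)\big),
\]
with a universal sign.
\end{lemma}

\begin{proof}
As $\chi_\lambda$ vanishes on $G_v$ for $v\in S'$, the class $\beta(\xi)$ is represented by $(\chi_\lambda\cup x,0)$. In \eqref{pairing} we may take $e=-\chi_\lambda\cup\varphi$, and $b_v=0$ for $v\in S'$. These places then contribute nothing.

For $v\in\{\lambda,\bar\lambda\}$ we have $x_v=du_v$, where $u_v=(\Fr_v-1)^{-1}x(\Fr_v)$. So we may take $b_v=-\chi_\lambda\cup u_v$, and the contribution of $v$ is
\[
\inv_v\big(\chi_\lambda\cup(\varphi-u_v\cup x'^c)\big).
\]
The second factor is an unramified $1$-cocycle whose value at $\Fr_v$ is $f(\Fr_v)$. By Lemma~\ref{chars}(ii) and the formula for the tame symbol, the invariant is $\pm f(\Fr_v)$, with a sign that depends only on conventions.
\end{proof}

\subsection{Passage to the limit}
From now on assume that $z_K\ne0$. Fix a model of $C(T)$ as in Lemma~\ref{model}, with matrix $A^0$. By Lemma~\ref{unram}, $z_K$ corresponds to a column $\mathbf z^0$ with $A^0\mathbf z^0=0$. The functional $\langle\,\cdot\,,z_K^c\rangle$ corresponds to a row $\mathbf y^0$ with $\mathbf y^0A^0=0$. Both are non-zero, the second by \eqref{fdual} and \eqref{compare}.

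Let $\LL=\OO[[X_1,X_2]]$. For each $m$ choose two characters as in Lemma~\ref{nonsplit}, ramified at different primes of $\PP$. Together they form a twist $(\nn_m,\chi_m)$ with group ring
\[
R_m=\LL/\big((1+X_1)^{p^m}-1,\ (1+X_2)^{p^m}-1\big).
\]
For $w\in\Sigma$ we have $\chi_m(\Fr_w)=((1+X_1)(1+X_2))^{e_w}$. Choose a model of $C(T_{R_m})$ lifting that of $C(T)$, with matrix $A_m$. Let $\mathbf z_m$ and $\mathbf y_m$ be the column and the row attached to $z_{\nn_m,\chi_m}$ and to its conjugate.

Fix a non-principal ultrafilter on the positive integers. Limits will be taken along it, and ``for most $m$'' will mean ``for all $m$ in a set of the ultrafilter''. Since $\LL$ is compact and the kernels of $\LL\to R_m$ tend to zero, every sequence of elements $r_m\in R_m$ has a limit in $\LL$. Let $A,\mathbf z,\mathbf y$ be the limits of $A_m,\mathbf z_m,\mathbf y_m$. Then $A\mathbf z=0$ and $\mathbf yA=0$. By \eqref{norm}, their values at $X_1=X_2=0$ satisfy
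\begin{equation}\label{origin}
A(0)=A^0,\qquad \mathbf z(0)\in\OO^\times\mathbf z^0,\qquad\mathbf y(0)\in\OO^\times\mathbf y^0.
\end{equation}

\begin{prop}\label{adjugate}
The $d\times d$ matrix $\mathbf{zy}$ lies in $\LL\cdot\adj(A)$.
\end{prop}

\begin{proof}
The ring $\LL$ is normal and $\mathbf{zy}\neq0$. It is therefore enough to prove that $\mathbf{zy}\in\LL_\pp\adj(A)$ for every prime $\pp$ of height one. Fix $\pp$, put $D=\LL/\pp$, and let $\kappa$ be the fraction field of $D$. As $\det A=0$, the kernel of $A$ over $\kappa$ has dimension $r\ge1$. Let $\xi_1,\dots,\xi_r\in D^d$ be a basis of it.

\medskip\noindent\emph{Step 1. Cocycles attached to the kernel.}
The ring $D$ is a two-dimensional hypersurface. Choose a system of parameters $q_1,q_2$ and put $D_s=D/(q_1^s,q_2^s)$, a finite Gorenstein ring. Let $s(m)\le m$ be the largest $s$ such that $D_s$ is a quotient of $R_m$ in which $A_m$ and $A$ agree. Then $s(m)\to\infty$.

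Each $\xi_i$ defines a class in $H^1(C(T_{D_{s(m)}}))$ for the twist $(\nn_m,\chi_m)$. Choose an underlying cocycle $x_{i,m}$, and choose cochains with $d\varphi_{ij,m}=x_{i,m}\cup x_{j,m}^c$ as in \S\ref{firstorder}. Let $\eta_{j,m}$ be the row representing $\langle\,\cdot\,,x_{j,m}^c\rangle$, and let $\eta_j\in D^d$ be the limit of these rows. Then $\eta_jA=0$.

Let $\GG=\prod_mG_K$, regarded as an abstract group. An element $g=(g_m)$ acts on $T$ and on $\ZZ_p(1)$ through $\lim g_m\in G_K$, and on $D$ through $\lim\chi_m(g_m)$. This defines an action on $\mathbf V=T\otimes_\OO\kappa$. The limits
\[
x_i(g)=\lim x_{i,m}(g_m),\qquad\varphi_{ij}(g)=\lim\varphi_{ij,m}(g_m)
\]
define cocycles $x_i:\GG\to T\otimes D$ and cochains $\varphi_{ij}$ with $d\varphi_{ij}=x_i\cup x_j^c$.

We claim that the $x_i$ are linearly independent in $H^1(\GG,\mathbf V)$, and that the $\eta_j$ are linearly independent.

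Suppose first that $a_1,\dots,a_r\in D$ have the following property:
\begin{equation}\label{star}
\text{for every $s$, the cocycle $\textstyle\sum a_ix_{i,m}$ is a coboundary in $T_{D_s}$ for most $m$.}
\end{equation}
By Proposition~\ref{duality}(iii), the image of $\sum a_i\xi_i$ in every $D_s^d$ is killed by $\pi^b$ and by
\[
\delta=\prod_{w\in\Sigma}\Big(\big((1+X_1)(1+X_2)\big)^{he_w}-1\Big).
\]
The $e_w$ are non-zero, so $\pi\nmid\delta$. Hence one of $\pi^b$ and $\delta$ is non-zero in the domain $D$. It follows that $\sum a_i\xi_i=0$, and so all the $a_i$ vanish.

Now suppose there is a relation among the $x_i$ in $H^1(\GG,\mathbf V)$. After clearing denominators it reads $\sum a_ix_i(g)=(g-1)u$ for all $g\in\GG$, with $a_i\in D$ and $u\in T\otimes D$. For fixed $s$ and most $m$, the corresponding identity holds in $T_{D_s}$ on all of $G_K$. Otherwise we could choose elements $g_m$ violating it for most $m$, and $g=(g_m)$ would violate the relation. Thus \eqref{star} holds. A relation $\sum a_j\eta_j=0$ also implies \eqref{star}, by Proposition~\ref{duality}(i). This proves the claim. Since $A$ is square, the $\eta_j$ form a basis of its left kernel over $\kappa$.

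\medskip\noindent\emph{Step 2. Commutators.}
Let $\HH\subset\GG$ be the kernel of the action on $\mathbf V$, $\mathbf V^c$ and $\ZZ_p(1)$. It is stable under $g\mapsto g^c$.

As $\pp$ has height one, it does not contain both $X_1$ and $X_2$; say $X_1\notin\pp$. Then $\theta=1+X_1\in\kappa$ satisfies $\theta^2\ne1$. Let $\tau_m$ be an element of the inertia group at the first auxiliary prime with $\chi_m(\tau_m)=1+X_1$. The element $\tau=(\tau_m)$ acts on $\mathbf V$ by $\theta$, on $\mathbf V^c$ by $\theta^{-1}$, and trivially on $\ZZ_p(1)$.

This has two consequences. First, $\mathbf V$ and $\mathbf V^c$, which are absolutely irreducible by \textbf{H1}, are not isomorphic. Second, $\tau$ is central in $\GG/\HH$, so $H^1(\GG/\HH,\mathbf V)=0$ and the restrictions of the $x_i$ to $\HH$ are linearly independent.

For $g\in\HH$ put
\[
\mathbf w(g)=\big((x_i(g))_i,\ (x_i(g^c))_i\big)\in\mathbf V^r\oplus(\mathbf V^c)^r.
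\]
The $\kappa$-span of these vectors is $\GG$-stable. It projects onto each of the two summands, by linear independence and absolute irreducibility. Since $\mathbf V\not\cong\mathbf V^c$, it is the whole space.

For $g,g'\in\HH$ we have $\varphi_{ij}(gg')=\varphi_{ij}(g)+\varphi_{ij}(g')-(x_i(g),x_j(g'^c))$. Hence the commutator $\gamma=[g,g']$ satisfies
\[
\varphi_{ij}(\gamma)=(x_i(g'),x_j(g^c))-(x_i(g),x_j(g'^c)).
\]
Define the $r\times r$ matrix $E(\gamma)=(\varphi_{ij}(\gamma)+\varphi_{ij}(\gamma^c))_{i,j}$. It is the value at $(\mathbf w(g),\mathbf w(g'))$ of a $\kappa$-bilinear map on $\mathbf V^r\oplus(\mathbf V^c)^r$. So the span of the $E(\gamma)$ contains every value of that map.

Choose $u,u'\in\mathbf V$ with $(u,u')=1$, and let $(a_i),(a'_i)\in\kappa^r$. On the vectors $((a_iu)_i,0)$ and $(0,(a'_iu')_i)$, the bilinear map takes the value $(\varepsilon a'_ia_j-a_ia'_j)_{i,j}$. Since $p$ is odd, these matrices span
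\[
\mathcal A=\{Z\in M_r(\kappa):Z^t=-\varepsilon Z\}.
\]
Fix commutators $\gamma_1,\dots,\gamma_N$ as above such that the span of the $E(\gamma_k)$ contains $\mathcal A$, and put $\gamma_0=1$.

View $\sigma$ diagonally in $\GG$ and put $g_k=\gamma_k\sigma$. Define $f_{ij}$ by \eqref{deff}, using $x_i$, $x_j$ and $\varphi_{ij}$. The elements $\gamma_k$ and $\gamma_k^c$ lie in $\HH$ and are killed by all the $x_i$. Therefore
\begin{equation}\label{variation}
f_{ij}(g_k)+f_{ij}(g_k^c)=f_{ij}(\sigma)+f_{ij}(\sigma^c)+E(\gamma_k)_{ij}.
\end{equation}

\medskip\noindent\emph{Step 3. New variables.}
Let $S_m$ consist of $S$ and the places dividing $\nn_m$. Fix $\nu\ge1$. For most $m$, the component $\gamma_{k,m}$ is a commutator of elements fixing $\mu_{p^\nu}$ and $\Tb$. It then fixes $K(S_m,\nu)$, which is abelian over $K(\mu_{p^\nu})$. The element $\sigma$ fixes this field by Remark~\ref{remhyp}(3). So there are integers $\nu_m\to\infty$ such that, for most $m$ and all $k$, the element $g_{k,m}$ fixes $K(S_m,\nu_m)$ and $g_{k,m}-1$ is invertible on $\Tb$.

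Apply Lemma~\ref{chars} to each $g_{k,m}$, with $S'=S_m$. Take $L$ so large that the action on $T_{D_{s(m)}}$ and all the $x_{i,m}$ and $\varphi_{ij,m}$ factor through $\Gal(L/K)$. We obtain $N+1$ characters with values in $\ZZ/p^{\nu_m}$, which we may take to be ramified at distinct new primes. Adjoin them to $\chi_m$. The group ring of the resulting twist is a quotient of
\[
\widetilde\LL=\LL[[Y_0,\dots,Y_N]].
\]
Choose models lifting the $A_m$ and pass to the limit as before. This gives $\widetilde A$, $\widetilde{\mathbf z}$ and $\widetilde{\mathbf y}$ over $\widetilde\LL$, with $\widetilde A\widetilde{\mathbf z}=0$ and $\widetilde{\mathbf y}\widetilde A=0$. At $Y=0$ they specialize to $A$ and, by \eqref{norm}, to unit multiples of $\mathbf z$ and $\mathbf y$. In particular $\widetilde{\mathbf z}\ne0$, so $\det\widetilde A=0$.

Let $A_{(k)}$ be the coefficient of $Y_k$ in $\widetilde A$. Over $D_s$, and for most $m$, it induces the connecting map of Lemma~\ref{bockstein} for the $k$-th new character. Applying that lemma for every $s$ gives
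\[
\eta_jA_{(k)}\xi_i=\pm\big(f_{ij}(g_k)+f_{ij}(g_k^c)\big)\quad\text{in }D.
\]
Consider the $r\times r$ matrix of linear forms
\[
\mathbf L(Y)=\sum_{k=0}^NY_k\,(\eta_jA_{(k)}\xi_i)_{j,i}.
\]
By \eqref{variation}, its set of values on $\kappa^{N+1}$ contains $\mathcal A$. So it maps some linear subspace of $\kappa^{N+1}$ isomorphically onto $\mathcal A$.

\medskip\noindent\emph{Step 4. Minors.}
Over $\kappa[[Y_0,\dots,Y_N]]$, row and column operations bring $\widetilde A$ to the form
\begin{equation}\label{normalform}
\mathrm{Id}_{d-r}\oplus\big(\mathbf L(Y)+\text{terms of degree}\ge2\big).
\end{equation}
If $\varepsilon=-1$, or if $r$ is even, then $\mathcal A$ contains an invertible matrix. This would give $\det\mathbf L\ne0$, contradicting $\det\widetilde A=0$. So $r$ is odd and $\mathcal A$ is the space of alternating matrices.

The minors of size $r-1$ of the generic alternating matrix of odd size $r$ have greatest common divisor $1$. Indeed, the $i$-th principal minor is non-zero and involves no variable of the $i$-th row, so a common factor involves no variable at all. (For $r=1$ the only minor is $1$.) The minors of size $r-1$ of $\mathbf L$ then have greatest common divisor $1$ as well. For a common factor is homogeneous, and its restriction to the subspace of Step 3 must be a non-zero constant.

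By \eqref{normalform} it follows that $\adj(\widetilde A)\ne0$. Thus $\widetilde A$ has rank $d-1$, and its right and left kernels are spanned by $\widetilde{\mathbf z}$ and $\widetilde{\mathbf y}$ over the fraction field. Hence
\[
Q\,\widetilde{\mathbf z}\widetilde{\mathbf y}=P\adj(\widetilde A)
\]
for coprime elements $P,Q$ of the factorial ring $\widetilde\LL$. Then $Q$ divides every entry of $\adj(\widetilde A)$. By \eqref{normalform}, the image of $Q$ in $\kappa[[Y_0,\dots,Y_N]]$ is non-zero, and its lowest homogeneous part divides every minor of $\mathbf L$ of size $r-1$. That part is therefore a non-zero constant, which means that $Q|_{Y=0}\notin\pp$. Setting $Y=0$ gives $\mathbf{zy}\in\LL_\pp\adj(A)$.
\end{proof}

\section{Applications}

\begin{thm}\label{main}
Suppose that $T$ satisfies \textup{\textbf{H1--H3}}, and that the initial class $z_K$ of an Euler system for $T$ is non-zero. Then $\dim H^1_f(K,V)=1$ and
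\[
\length\Sha(T)+\sum_{w\in\Sigma}t_w(T)\le2\ind(z_K).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{adjugate} and \eqref{origin}, the non-zero matrix $\mathbf z^0\mathbf y^0$ lies in $\OO\cdot\adj(A^0)$. So $A^0$ has rank $d-1$, and $H^1_f(K,V)$ has dimension one. Write $\ord$ for the least valuation of the entries of a matrix. The Smith normal form of $A^0$ gives
\begin{equation}\label{ineq}
\ord\mathbf z^0+\ord\mathbf y^0\ge\ord\adj(A^0)=\length H^2(C(T))_{\rm tors}.
\end{equation}
Let $j$ be the length of $H^1_f(K,T)/H^1(C(T))$. Both modules are free of rank one, and $H^1(C(T))=\ker A^0$ is saturated in $\OO^d$. Hence $\ord\mathbf z^0=\ind(z_K)-j$. By \eqref{fdual} and \eqref{compare}, we have $\ord\mathbf y^0=\ind(z_K^c)=\ind(z_K)$ and
\[
\length H^2(C(T))_{\rm tors}=\length\Sha(T)+\sum_{w\in\Sigma}t_w(T)-j.
\]
Substituting these in \eqref{ineq} cancels $j$ and proves the theorem.
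\end{proof}

We turn to diagonal cycles. Let $\Pi_n$ and $\Pi_{n+1}$ be conjugate self-dual cuspidal representations of $\mathrm{GL}_n$ and $\mathrm{GL}_{n+1}$ over $K$, cohomological for the trivial coefficient system. Assume that $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ has root number $-1$, and put $V_\Pi=(V_{\Pi_n}\otimes V_{\Pi_{n+1}})(n)$. This representation satisfies \textbf{H3}.

\begin{thm}[{Lai--Skinner \cite[Theorem 1.1]{LS}}]\label{laiskinner}
Assume \cite[Hypothesis 2.11]{LS}. There is a lattice $T_\Pi\subset V_\Pi$ for which the \'etale Abel--Jacobi images of Hecke translates of the diagonal cycle give classes $c_\nn$ with coefficients in $T_\Pi$ over the ring class fields of conductor $\nn$. Here $\nn$ runs over the square-free products of split primes outside a finite set. The trace of $c_{\nn\ell}$ to conductor $\nn$ is $P_\lambda(\Fr_\lambda)c_\nn$, where $\lambda\mid\ell$ and $P_\lambda$ is the Euler polynomial of $V_\Pi$ at $\lambda$.
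\end{thm}

Let $z_\Pi$ be the trace of $c_1$ to $K$.

\begin{cor}\label{ggp}
Assume \cite[Hypothesis 2.11]{LS}, and suppose that $T_\Pi$ satisfies \textup{\textbf{H1}} and \textup{\textbf{H2}}. If $z_\Pi\ne0$, then $\dim H^1_f(K,V_\Pi)=1$ and
\[
\length\Sha(T_\Pi)+\sum_{w\in\Sigma}t_w(T_\Pi)\le2\ind(z_\Pi).
\]
\end{cor}

\begin{proof}
The representation $V_\Pi$ is pure of weight $-1$ at every finite place \cite{Car}. Hence, over any finite extension of $K$, its local $H^1$ vanishes away from $p$, and $H^1_g=H^1_f$ above $p$. Abel--Jacobi images lie in $H^1_g$ \cite[Theorem B]{NN}, so the $c_\nn$ are Selmer classes. As $P_\lambda(1)$ is a unit for admissible $\ell$, they give an Euler system in the sense of Definition~\ref{es}. Now apply Theorem~\ref{main}.
\end{proof}

Let $E_1,E_2$ be modular elliptic curves over $F$ without complex multiplication, and write $\{n-1,n\}=\{a,b\}$ with $a$ odd. By \cite{NT} and base change to $K$, there is a $\Pi$ of the above weight such that $V_\Pi$ is spanned by
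\[
T=\big(\Sym^aT_pE_1\otimes\Sym^bT_pE_2\big)(1-n)\otimes_{\ZZ_p}\OO.
\]
We keep assuming that its root number is $-1$ and that \cite[Hypothesis 2.11]{LS} holds.

\begin{cor}\label{sym}
Suppose that $p>n$ and that the image of $G_K$ on $E_1[p]\times E_2[p]$ contains $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_p)$. Then $z_\Pi$ is divisible by $\prod_vc_v(E_1)$, where $v$ runs over the primes described in Theorem C.
\end{cor}

\begin{proof}
Since $a,b<p$, hypothesis \textbf{H1} holds, and therefore $T_\Pi\cong T$. An element acting as $(-1,1)$ on $E_1[p]\times E_2[p]$ fixes $\mu_p$ and acts as $-1$ on $\Tb$. This gives \textbf{H2}.

Let $w$ be either place above one of the primes $v$, and put $q=c_v(E_1)$. Tate's uniformization gives a basis $e_1,e_2$ of $T_pE_1$ in which $e_1$ spans $\ZZ_p(1)$ and a generator of the pro-$p$ quotient of $I_w$ acts as $\exp(q\,e_1\partial/\partial e_2)$. As $a<p$, the image of $e_1\partial/\partial e_2$ on $\Sym^aT_pE_1$ is the saturated submodule $e_1\Sym^{a-1}T_pE_1$. Since $H^1(I_w,T)=T_{I_w}(-1)$, we obtain $\Phi_w\cong T_0/qT_0$, where
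\[
T_0=\big(\Sym^{a-1}T_pE_1\big)\big(\tfrac{1-a}{2}\big)\otimes\big(\Sym^bT_pE_2\big)\big(-\tfrac b2\big)\otimes\OO.
\]
Both exponents $a-1$ and $b$ are even, so every element of $G_w$ has eigenvalue $1$ on $T_0$. In particular $\Fr_w$ fixes a vector of $T_0$ which is not divisible by $\pi$. Hence $t_w(T)\ge\ord_\pi(q)$.

There are two places above each $v$. If $z_\Pi\ne0$, Corollary~\ref{ggp} therefore gives $\ind(z_\Pi)\ge\sum_v\ord_\pi c_v(E_1)$. If $z_\Pi=0$ there is nothing to prove.
\end{proof}

In rank two no cohomological hypothesis is needed. Let $E/F$ be an elliptic curve of conductor $N^+N^-$, where the primes dividing $N^+$ split in $K$ and $N^-$ is a square-free product of inert primes. Suppose that $\phi:X\to E$ is a parametrization by the Shimura curve of discriminant $N^-$ and Eichler level $N^+$, taken modulo the centre. We normalize $\phi$ as usual, so that $\phi(T_\ell x)-a_\ell\phi(x)$ is torsion for $\ell\nmid N^+N^-$. Let $y_K\in E(K)$ be the trace of the image of a CM point of conductor $1$.

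\begin{cor}\label{cm}
Assume that $E[p]$ is absolutely irreducible over $K$, that $\mu_p\not\subset K$, and that $y_K$ has infinite order. Then $E(K)$ has rank one, $\Sha(E/K)[p^\infty]$ is finite, and
\[
\ord_p\Big(\#\Sha(E/K)[p^\infty]\cdot\prod_{w\mid N^+,\ w\nmid p}c_w(E)\Big)\le2\ord_p[E(K):\ZZ y_K].
\]
\end{cor}

\begin{proof}
If \textbf{H2} failed, $G_{K(\mu_p)}$ would act on $E[p]$ through unipotent elements. Its image would be a normal $p$-subgroup of an irreducible group, hence trivial. The image of $G_K$ would then be abelian, contrary to absolute irreducibility. Absolute irreducibility also gives $E(K[\nn])[p]=0$.

There are CM points $x_\nn\in X(K[\nn])$ such that, for split $\ell$,
\[
T_\ell x_\nn=\Fr_\lambda x_\nn+\Fr_{\bar\lambda}x_\nn+u\,\mathrm{Tr}_{K[\nn\ell]/K[\nn]}x_{\nn\ell},
\]
where $u$ divides the number of roots of unity in $K$ \cite[\S6]{CV}. For admissible $\ell$ we have $2-a_\ell\equiv\det(1-\Fr_\lambda)\not\equiv0\pmod p$. So the Kummer images of the points $\phi(x_\nn)$ form an Euler system for $T_pE$, and Theorem~\ref{main} applies.
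\end{proof}

\section{Concluding Remarks}

\subsection{Other Euler systems}
Theorem~\ref{main} uses nothing about the classes beyond Definition~\ref{es}. It therefore also applies, under \textbf{H1} and \textbf{H2}, to the theta cycles of \cite{Dis}, whose construction has hypotheses of its own. The de Rham condition entered only through the self-duality of the local conditions above $p$. The same proof works for any family of subspaces of the $H^1(K_v,V)$, $v\mid p$, which conjugation takes to its orthogonal complement. The classes need to satisfy these conditions only over the extensions in which the places above $p$ split completely.

\subsection{The remaining places}
Step 1 of the proof of Proposition~\ref{adjugate} needs $e_w\ne0$ in order to treat the prime $\pp=(\pi)$. This is why the sum runs over split places. A place which is inert or ramified over $F$ splits completely in every ring class $p$-extension of conductor prime to it, and our argument gives no Tamagawa factor there. Nor does it give a factor at the places above $p$, where the Tamagawa number depends on a choice of de Rham lattice.

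\subsection{The opposite inequality}
We have proved an inequality only. Equality cannot hold for every Euler system, since one may multiply a system by $\pi$. For Heegner points, equality is essentially the $p$-part of the conjecture of Gross and Zagier. This raises the following.

\medskip\noindent\textbf{Question.} Suppose that $\Pi$ ramifies only at split places prime to $p$. Can the test vector and the lattice in Theorem~\ref{laiskinner} be normalized, in automorphic terms, so that Corollary~\ref{ggp} becomes an equality?

\end{document}
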